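# Failure of the Lieb–Yngvason conjecture and saturation of binding for partially attractive 3D Bose gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study three-dimensional bosons with a sign-changing radial pair potential of finite range. Lieb and Yngvason conjectured that the energy per particle at low density $\rho$ is asymptotic to $4\pi a\rho$ whenever the scattering length $a$ is positive and no number of particles binds. We disprove this with a continuous potential whose energy per particle vanishes at every density. We also answer a question of Seiringer: for every $a<0$, there is a potential of scattering length $a$ that binds three and four particles, and no other number. Both proofs build on the local exclusion method of Triay and Visconti [17].

## 1. Introduction

A dilute Bose gas is expected to feel its interaction only through the scattering length $a$. The basic instance of this principle is the formula
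$$
e(\rho)=4\pi a\rho\,(1+o(1)),\qquad \rho\to0,\tag{1}
$$
for the ground state energy per particle. For nonnegative potentials, the upper bound goes back to Dyson [5] and the lower bound is due to Lieb and Yngvason [14]. The next order is now known as well [2, 8], again for nonnegative potentials.

When the potential has an attractive part, the particles may form clusters of negative energy, and (1) is then false. Baumgartner [3] showed that this can happen even if $a>0$ and two particles do not bind. Lieb and Yngvason conjectured that there is no other obstruction, so that (1) "requires only a positive scattering length *and* the absence of any many-body, negative energy bound state" [14]; see also [13, Chapter 2]. Lee [10] and Yin [18] confirmed this for sufficiently shallow or narrow negative parts, and Yin proved the upper bound in general.

In the opposite direction, Seiringer [16] proved that $a<0$ forces some number of particles to bind. He asked whether infinitely many particle numbers must then bind, as they do when the potential has a negative integral.

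In the present work, we answer both questions in the negative. Each answer needs an exact lower bound on the energy of arbitrarily many attracting bosons. Our starting point is the method by which Triay and Visconti [17] proved stability in the presence of three-body repulsion. They split the attraction according to the local number of particles. The repulsion pays for it in crowded regions, and the kinetic energy pays for it in sparse ones. Local exclusion principles of this kind originate in [6] and were developed for bosons in [15]. The estimates of [17] allow an error proportional to the number of particles, and most of our work goes into removing that error.

**Organisation of the paper.** Section 2 introduces the model and states Theorems 1 and 2, which are proved in Sections 3 and 4. Both proofs use the local exclusion bounds of Proposition 3, established in Section 5. Appendix A treats the confinement energy of a large cluster.

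## 2. Mathematical model and main results

Let $v:\mathbb R^3\to\mathbb R$ be bounded, radial and compactly supported, and set
$$
H_N=\mathcal K+\sum_{1\le i<j\le N}v(x_i-x_j),\qquad \mathcal K=\sum_{i=1}^N-\Delta_i .
$$
The bottom $E_N$ of the spectrum is the same on $L^2(\mathbb R^{3N})$ as on its symmetric subspace, so we impose no symmetry. We put $E_0=0$. Separating clusters gives $E_N\le E_n+E_{N-n}$. Following [16], we say that $N\ge2$ particles *bind* if
$$
E_N<\min_{1\le n<N}(E_n+E_{N-n}).
$$
By the HVZ theorem [4, Chapter 3], $H_N$ then has a ground state in the internal variables, that is, with the centre of mass removed. This state is unique and positive. We transfer translation invariant inequalities to the internal variables by tensoring with a Gaussian in the centre of mass and letting its width diverge.

The scattering length is defined by
$$
8\pi a=\inf\Big\{\int_{\mathbb R^3}2|\nabla f|^2+v|f|^2:\ f-1\in C_c^\infty(\mathbb R^3)\Big\}.
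$$
We write $e(\rho)$ for the limit of $E(N,L)/N$ as $N\to\infty$ and $N/L^3\to\rho$, where $E(N,L)$ is the Dirichlet ground state energy in a cube of side $L$.

**Theorem 1 (Failure of the Lieb–Yngvason conjecture).** *There is a continuous, radial, compactly supported potential $v$ with $v(0)>0$ such that:*

*(a) $a>0$, and $\sum_{i<j}v(x_i-x_j)\ge-CN$ for all configurations;*

*(b) for every $N\ge2$, there is $\delta_N>0$ with $H_N\ge\delta_N\mathcal K$;*

*(c) $e(\rho)=0$ for every $\rho>0$.*

We make three comments on this result.

1. Property (b) is stronger than $H_N\ge0$. It also excludes bound states and resonances at zero energy, so the conjecture fails even if these are forbidden too.
2. The trial states that prove (c) are admissible for periodic and Neumann boundary conditions. Hence (1) fails for those as well.
3. The potential lies on the boundary of the set of non-binding potentials, since necessarily $\delta_N\to0$, and it is not superstable. The theorem does not address versions of the conjecture that assume a hard core or a margin $\delta_N$ independent of $N$.

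The potential has a repulsive shell, inside which $n$ particles can be confined at a cost $4\pi^2n+o(n)$. A positive definite term with zero mean-field energy returns $4\pi^2n-o(n)$ through correlations. The main difficulty is to keep the gain below the cost for every finite $n$.

**Theorem 2 (Saturation of binding).** *For every $a\in(-\infty,0)$, there is a bounded, radial, compactly supported potential with scattering length $a$ for which $N$ particles bind if and only if $N\in\{3,4\}$. Moreover,*
$$
E_{4m+r}=mE_4+E_r,\qquad m\ge0,\quad 0\le r\le3 .\tag{2}
$$

Here we have two comments.

1. The potential is integrable, as required in [16]. No exact tuning is involved: the proof covers all large barrier heights and, for each of them, an interval of well depths.
2. Since the potential is bounded, clusters exchange particles by tunnelling at all distances. This could produce a weak attraction, which has to be excluded uniformly in $N$.

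## 3. Proof of Theorem 1

Section 3.1 collects the tools common to both theorems. We construct the potential in Section 3.2 and the trial states in Section 3.3.

### 3.1. Local exclusion bounds and cluster decomposition

For $I\subset[0,\infty)$, let $\mathcal N(I)$ be the number of pairs $i<j$ with $|x_i-x_j|\in I$. The first estimate below is a case of [17, Proposition 5]. The other two are obtained by similar box decompositions.

**Proposition 3 (Local exclusion bounds).** *There are universal constants $C,c>0$ such that the following hold.*

*(i) For every configuration of $N$ points,*
$$
\mathcal N([0,2])\le CN+C\mathcal N([0,1/2]).\tag{3}
$$

*(ii) Let $w$ be real, continuous and positive definite. Let $0\le\varphi\le1$ be radial, equal to $1$ on $B(0,9)$ and to $0$ outside $B(0,10)$. Then*
$$
\sum_{i<j}(\varphi w)(x_i-x_j)\ge-w(0)\Big(\frac N2+125\,\mathcal N([2,17])\Big).\tag{4}
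$$

*(iii) For every finite nonempty $Y\subset\mathbb R^3$,*
$$
-\Delta_z+\sum_{y\in Y}\mathbf 1(|z-y|\le1)\ge c\,(1+\operatorname{dist}(z,Y))^{-4}.\tag{5}
$$

We shall use the IMS formula [4] with partitions of unity of product form. Let $\theta(t)=\frac\pi2\min(t_+,1)$. Given finitely many Lipschitz functions $\sigma_e$ and a set $\Gamma$ of indices, put
$$
\chi_\Gamma=\prod_{e\in\Gamma}\cos\theta(\sigma_e)\prod_{e\notin\Gamma}\sin\theta(\sigma_e).
$$
Then
$$
\sum_\Gamma\chi_\Gamma^2=1,\qquad \sum_\Gamma|\nabla\chi_\Gamma|^2=\frac{\pi^2}4\sum_e|\nabla\sigma_e|^2\,\mathbf 1(0<\sigma_e<1).\tag{6}
$$
Where $\chi_\Gamma\ne0$, we have $\sigma_e<1$ for $e\in\Gamma$ and $\sigma_e>0$ for $e\notin\Gamma$.

A configuration is *$R$-connected* if any two of its points are joined by a chain of its points with steps at most $R$. We write $H^U_G$ for the Hamiltonian of the particles in $G$ with pair potential $U$, and $H_n^U$ when $G=\{1,\dots,n\}$.

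**Lemma 4 (Cluster decomposition).** *Let $U$ be bounded, radial and nonnegative for $|x|>\ell$. Take $\sigma_{ij}=|x_i-x_j|-\ell$, so that $\Gamma$ is a graph on $\{1,\dots,N\}$. Then, for $f\in H^1(\mathbb R^{3N})$,*
$$
\big\langle f,\big(H_N^U+5\mathcal N([\ell,\ell+1])\big)f\big\rangle\ge\sum_\Gamma\ \sum_{G\text{ component of }\Gamma}\langle\chi_\Gamma f,H^U_G\chi_\Gamma f\rangle .
$$
*Where $\chi_\Gamma\neq0$, each component is $(\ell+1)$-connected, and different components are more than $\ell$ apart.*

*Proof.* The support properties follow from those stated after (6). In particular, the interactions between components are nonnegative. Since $|\nabla\sigma_{ij}|^2=2$ and $\pi^2/2<5$, the IMS formula gives the inequality. ∎

### 3.2. Construction of the potential and absence of bound states

The Dirichlet Laplacian on $B(0,1/2)$ has lowest eigenvalue $\kappa=4\pi^2$, with normalised eigenfunction $u_0(x)=\sin(2\pi|x|)/(\sqrt\pi|x|)$. For a unit vector $\omega$, repeated integration by parts gives
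$$
\int e^{ik\omega\cdot x}u_0^2\,dx=\frac4k\int_0^{1/2}\frac{\sin^2(2\pi r)}r\sin(kr)\,dr=\frac{64\pi^2\cos(k/2)}{k^4}+O(k^{-5}).\tag{7}
$$
This function of $k$ therefore has arbitrarily large zeros. We shall choose an increasing sequence $k_1,k_2,\dots$ of them.

Fix a continuous $\varphi$ as in Proposition 3. Fix also a continuous radial function $0\le b\le1$ that vanishes for $|x|\le1$ and $|x|\ge18$, is positive in between, and equals $1$ for $2\le|x|\le17$. Define
$$
w(x)=2\kappa\sum_{l\ge1}2^{-l}\,\frac{\sin(k_l|x|)}{k_l|x|},\qquad U=\varphi w+(252\kappa+1)b,\qquad v=U+6b .
$$
The series converges uniformly and its terms are positive definite. Thus $v$ is continuous and $v(0)=2\kappa$. By (4), we also have $\sum_{i<j}v(x_i-x_j)\ge-\kappa N$.

Write $D(X)$ for the diameter of a configuration $X$. The cost of confining $n$ particles is measured by
$$
\mathcal A_n=\mathcal K+\sum_{i<j}b(x_i-x_j)+\kappa n\,\mathbf 1(D>4),\qquad \mu_n=\inf\operatorname{spec}\mathcal A_n .
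$$
These objects do not depend on the $k_l$. The next lemma is proved in Appendix A.

**Lemma 5 (Confinement energy).** *We have $\mu_n>0$ for $n\ge2$, and $\liminf_{n\to\infty}\mu_n/n\ge\kappa$.*

For $n\ge2$, let $J(n)$ be the largest $J\in\{0,\dots,n\}$ with $\kappa(1-2^{-J})n<\mu_n$, and put
$$
\gamma_n=1-\kappa(1-2^{-J(n)})\,n/\mu_n\in(0,1].
$$
By Lemma 5, $J(n)$ is well defined and tends to infinity. Hardy's inequality and $\mu_n>0$ provide a constant $C_n$ with $\sum_{i<j}|x_i-x_j|^{-1}\le C_n\mathcal A_n$. We choose the zeros $k_l$ so that
$$
k_{J(n)+1}\ge4\kappa C_n/\gamma_n\qquad\text{for all }n\ge2 .\tag{8}
$$
This is possible because $J(n)\to\infty$, so each $k_l$ is subject to finitely many conditions.

Consider an $11$-connected configuration of $n$ points with $D>4$. Every particle has another one at distance more than $2$. By connectedness, it then has one at a distance in $(2,13]$. Thus, on all $11$-connected configurations,
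$$
\sum_{i<j}b(x_i-x_j)\ge\mathcal N([2,17])\ge\frac n2\,\mathbf 1(D>4).
$$

We now distinguish, for each term of $w$, between clusters with many and with few particles. For the terms $l\le J(n)$, we use (4). The remaining terms have total modulus at most $2\kappa/(k_{J(n)+1}|x|)$, and we use (8). On functions supported on $11$-connected configurations, this yields
$$
H_n^U\ge\mathcal A_n-\kappa(1-2^{-J(n)})n-\frac{\gamma_n}2\mathcal A_n\ge\frac{\gamma_n}2\mathcal A_n\ge\frac{\gamma_n}2\mathcal K .\tag{9}
$$
Let $\delta_N=\min_{2\le n\le N}\gamma_n/2$. Apply Lemma 4 with $\ell=10$, and note that $\sum_\Gamma\|\nabla(\chi_\Gamma f)\|^2\ge\|\nabla f\|^2$. We obtain
$$
H_N\ge\delta_N\mathcal K+\sum_{i<j}b(x_i-x_j),
$$
which proves (b).

For the scattering length, let $f-1\in C_c^\infty(\mathbb R^3)$. Localise $f$ with $\cos\theta(|x|-10)$ and $\sin\theta(|x|-10)$. Using (9) with $n=2$ on the first piece and $U\ge0$ on the second gives
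$$
\int2|\nabla f|^2+v|f|^2\ge\int2\delta_2|\nabla f|^2+b|f|^2 .
$$
The right-hand side is bounded away from zero, because $\|f-1\|_6\le C\|\nabla f\|_2$. This completes the proof of (a).

### 3.3. Clusters with vanishing energy per particle

Let $\mathfrak h=\bigoplus_{l\ge1}L^2(\mathbb S^2)$, with normalised surface measure, viewed as a real Hilbert space. Put
$$
\xi(x)=\big((2^{1-l}\kappa)^{1/2}e^{ik_l\omega\cdot x}\big)_{l\ge1},\qquad S=\frac1{\sqrt n}\sum_{i=1}^n\xi(x_i).
$$
Then $\langle\xi(x),\xi(y)\rangle=w(x-y)$. Since $v=w$ on $B(0,1)$,
$$
\sum_{i<j}v(x_i-x_j)=\frac n2\|S\|^2-\kappa n\qquad\text{on }B(0,1/2)^n .\tag{10}
$$

Let $x_1,\dots,x_n$ be independent with density $u_0^2$. The vectors $\xi(x_i)$ are bounded, and they are centred because the $k_l$ are zeros of (7). By the central limit theorem in separable Hilbert spaces [9, Chapter 10], $S$ converges in law to a centred Gaussian vector $S_\infty$.

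For every $\eta>0$, the probability $p_\eta=\mathbb P(\|S_\infty\|<\eta)$ is positive. Indeed, by separability, $S_\infty$ lies in some open ball of radius $\eta/\sqrt2$ with positive probability. Moreover, it has the law of $(S_\infty-S_\infty')/\sqrt2$, where $S_\infty'$ is an independent copy.

Let $S^{(J)}$ consist of the first $J$ components of $S$. It is Lipschitz on $\mathbb R^{3n}$ with constant $\sqrt{2\kappa}\,k_J$, and $\mathbb E\|S-S^{(J)}\|^2=2^{1-J}\kappa$. We use the trial state
$$
\Psi=F\,u_0^{\otimes n},\qquad F=\min\big\{1,(2-\|S^{(J)}\|/\eta)_+\big\}.
$$
Since $F=1$ when $\|S\|<\eta$, we have $\liminf_n\|\Psi\|^2\ge p_\eta$, for every $J$. The equation for $u_0$ gives $\|\nabla\Psi\|^2=\kappa n\|\Psi\|^2+\mathbb E|\nabla F|^2$. Combining this with (10),
$$
\langle\Psi,H_n\Psi\rangle=\mathbb E|\nabla F|^2+\frac n2\mathbb E\big[F^2\|S\|^2\big]\le\frac{2\kappa k_J^2}{\eta^2}+2n\eta^2\|\Psi\|^2+2^{-J}\kappa n .
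$$
Let $\epsilon_n$ be the Dirichlet ground state energy per particle of $H_n$ in $B(0,1/2)$. Taking $n\to\infty$, then $J\to\infty$, and then $\eta\to0$, we find that $\epsilon_n\to0$.

Finally, fix $\rho>0$ and $n>20^3\rho$. A large cube of density $\rho$ has room for $\lfloor N/n\rfloor+1$ such balls with centres at least $20$ apart. Particles in different balls do not interact. Put $n$ particles in every ball but one, and the remaining ones in the last ball. This gives $\limsup E(N,L)/N\le\epsilon_n$. Since $E(N,L)\ge0$ by (b), letting $n\to\infty$ proves (c). ∎

## 4. Proof of Theorem 2

We use a narrow spherical well inside a high barrier:
$$
v(x)=\begin{cases}h^{-4}(|x|-1)^2-\lambda h^{-2}&\text{if }\big||x|-1\big|<\varepsilon,\\ M&\text{if }\big||x|-1\big|\ge\varepsilon\text{ and }|x|\le5,\\ 0&\text{if }|x|>5,\end{cases}\qquad \lambda\in[1.41,1.42].
$$
We first fix a small $\varepsilon$, then a small $h$, and finally take $M$ large. After Lemma 6, constants may depend on $\varepsilon$ and $h$, but never on $\lambda$, $M$ or the number of particles.

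A pair at a distance in $(1-\varepsilon,1+\varepsilon)$ is a *bond*. Any other pair at distance at most $5$ is a *collision*, and $\mathcal W$ counts the collisions. Let $\Omega_n$ be the set of configurations of $n$ pairwise bonded points.

There are no five equidistant points in $\mathbb R^3$, so $\Omega_5$ is empty for small $\varepsilon$. For $2\le n\le4$ and small $\varepsilon$, the vector $s=(|x_i-x_j|-1)_{i<j}$ identifies $\Omega_n$, modulo isometries, with an open cube.

In this section, $U$ is the potential $v$ with $M$ replaced by $M-6$, so that $H_n=H_n^U+6\mathcal W$. We set
$$
\alpha=0.028\,h^{-2},\qquad\beta=0.03\,h^{-2}.
$$

### 4.1. Energy of a single cluster

**Lemma 6.** *One can fix $\varepsilon$ and $h$ so that the following hold for all large $M$.*

*(a) $E_3<0$ and $E_4\le-7\beta$. If $\lambda=1.42$, then $E_2<0$.*

*(b) On functions supported on $3$-connected configurations, $H_n^U\ge-\alpha n$ for $n\ne4$, and $H_4^U\ge-12h^{-2}\mathbf 1_{\Omega_4}$. If $\lambda=1.41$, then $H_2^U\ge0$ on these functions.*

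*Proof.* **Step 1: Clusters with many particles.** In a $3$-connected configuration, a particle $i$ that takes part in no collision is bonded to all the others. Indeed, a step of length at most $3$ from $i$, or from a particle bonded to $i$, ends within distance $5$ of $x_i$. There are thus at most four such particles. Consequently,
$$
\mathcal W\ge1\ \text{ outside }\Omega_n,\qquad\mathcal W\ge\frac{n-4}2\ge\frac n{10}\ \text{ if }n\ge5 .\tag{11}
$$
For $n\ge5$, (3) and (11) bound the number of bonds by $C\mathcal W$. The potential energy is then at least $(M-6-Ch^{-2})\mathcal W\ge0$. For $n=4$, the claim follows from (11) and $U\ge-2h^{-2}$.

**Step 2: Clusters with few particles.** On $\Omega_n$, with $2\le n\le4$, the functions $\Delta s_e$ are bounded and
$$
(\nabla s_e\cdot\nabla s_{e'})_{e,e'}=G_n+O(|s|).
$$
Here $G_n$ has entries $2$ on the diagonal, $1/2$ for edges sharing a vertex, and $0$ otherwise. Its eigenvalues are $(2)$, $(3,\frac32,\frac32)$ and $(4,2,2,2,1,1)$ for $n=2,3,4$. Hence $\omega_n=\operatorname{Tr}G_n^{1/2}$ takes the values
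$$
\omega_2=\sqrt2=1.4142\ldots,\qquad\omega_3=\sqrt3+\sqrt6=4.1815\ldots,\qquad\omega_4=4+3\sqrt2=8.2426\ldots
$$

Let $\Phi=s\cdot G_n^{-1/2}s/(2h^2)$ on $\Omega_n$, extended to a smooth function with bounded derivatives. We use the inequality $\mathcal K\ge t\Delta\Phi-t^2|\nabla\Phi|^2$ with $t=1-C\varepsilon$. For suitable universal constants $C$ and $C'$, we have on $\Omega_n$
$$
t^2|\nabla\Phi|^2\le h^{-4}|s|^2,\qquad t\Delta\Phi\ge h^{-2}(\omega_n-C'\varepsilon).
$$
Outside $\Omega_n$, the collision provided by (11) dominates all other terms when $M$ is large. Fix $\varepsilon$ with $C'\varepsilon\le0.004$. Then, on $3$-connected configurations,
$$
H_n^U\ge h^{-2}\Big(\omega_n-\tbinom n2\lambda-0.004\Big).
$$
Taking $n=2,3$ completes the proof of (b).

For (a), take the trial function $e^{-\Phi}$, multiplied by a fixed cutoff in $s$ that is supported in $\Omega_n$ and equals $1$ near $s=0$. Lebesgue measure on the internal variables has a smooth positive density in the coordinates $s$. Rescaling $s$ by $h$ therefore gives
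$$
E_n\le h^{-2}\Big(\omega_n-\tbinom n2\lambda+o(1)\Big)\qquad\text{as }h\to0,
$$
uniformly in $\lambda$ and $M$. We fix $h$ so that the error is at most $0.004$. ∎

Since $7\lfloor n/4\rfloor\ge n$ for $n\ge4$, subadditivity gives
$$
E_n\le-\beta n\qquad\text{for }n\ge4 .\tag{12}
$$
Lemma 4 with $\ell=2$ and Lemma 6 give $E_n\ge-\alpha n$ for $n\le3$. Thus four particles bind. Let $\psi>0$ be their normalised internal ground state. By uniqueness, it is invariant under permutations and under $O(3)$.

### 4.2. The four-body ground state

**Lemma 7.** *For large $M$, the following hold.*

*(a) $\tau:=\|(2+D)^{15}\,\mathbf 1_{\Omega_4^c}\,\psi\|\le CM^{-1/4}$.*

*(b) Let $f\ge0$ be an $H^1$ function of the internal variables of four particles, supported on $3$-connected configurations. If $\langle f,H_4^Uf\rangle<0$, then $\langle\psi,\mathbf 1_{\Omega_4}f\rangle\ge c\|f\|$.*

*Proof.* Since $E_4<0$, we have $\|\nabla\psi\|^2+M\langle\psi,\mathcal W\psi\rangle\le12h^{-2}$. By Lemmas 4 and 6, $H_4\ge-4\alpha$ on functions that vanish on $\Omega_4$. For bounded Lipschitz $g$ vanishing there, we obtain the Agmon-type estimate
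$$
(7\beta-4\alpha)\|g\psi\|^2\le\langle g\psi,(H_4-E_4)g\psi\rangle=\||\nabla g|\psi\|^2 .
$$
First take $g=\min\{(D-2)_+,1\}$. Every configuration outside $\Omega_4$ with $D\le3$ has a collision, so $\|\mathbf 1_{\Omega_4^c}\psi\|^2\le C/M$. Next take $g=\min\{(D-2)_+,m\}^p$ and let $m\to\infty$. Induction on $p$ gives $\|(2+D)^p\psi\|\le C_p$. The Cauchy–Schwarz inequality now proves (a).

If (b) fails, there is a sequence with $M\to\infty$, $\|f\|=1$ and $\langle\psi,\mathbf 1_{\Omega_4}f\rangle\to0$. We may assume that $\lambda$ and $E_4$ converge. The functions $f$ are bounded in $H^1$, have uniformly bounded supports, and satisfy $\langle f,\mathcal Wf\rangle\to0$. By Rellich's theorem and (11), a subsequence converges in $L^2$ to a normalised $f_\infty\ge0$ that vanishes outside $\Omega_4$.

Along a further subsequence, $\psi$ converges in $L^2(\Omega_4)$ to an $O(3)$-invariant function $\psi_\infty\ge0$, which is normalised by (a). It solves a Schrödinger equation with bounded potential in $\Omega_4$. Since $\Omega_4$ is connected modulo isometries, Harnack's inequality gives $\psi_\infty>0$ on $\Omega_4$. Thus $\langle\psi_\infty,f_\infty\rangle>0$, a contradiction. ∎

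For a set $B$ of four particles, let $X_B$ be their configuration and $z_B$ their centre of mass. Let $P_B$ be the projection onto $\psi$ in their internal variables. It preserves positivity and commutes with functions of $z_B$ and of the other particles. For nonnegative functions $f_\gamma$, Minkowski's inequality gives
$$
\sum_\gamma\|P_Bf_\gamma\|^2\le\Big\|P_B\Big(\sum_\gamma f_\gamma^2\Big)^{1/2}\Big\|^2,\tag{13}
$$
and likewise for integrals over $\gamma$.

Let $\mathbf 1_B$ be the indicator that $B$ is an *isolated tetrahedron*: $X_B\in\Omega_4$, and every other particle is at distance more than $2$ from $X_B$.

**Corollary 8.** *For large $M$, every $n$ and every nonnegative $f\in H^1(\mathbb R^{3n})$,*
$$
\langle f,H_nf\rangle\ge\langle f,(\mathcal W-\alpha n)f\rangle-C\sum_{|B|=4}\|P_B\mathbf 1_Bf\|^2 .\tag{14}
$$

*Proof.* Apply Lemma 4 with $\ell=2$, noting that $\mathcal N([2,3])\le\mathcal W$. Lemma 6 handles the components that do not have four particles.

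For a component $B$ of size four, drop the kinetic energy of $z_B$, and fix $z_B$ and the other particles. The bound $H_4^U\ge-12h^{-2}$ and Lemma 7(b) show that $B$ contributes at least
$$
-C\|P_B\mathbf 1(X_B\in\Omega_4)\chi_\Gamma f\|^2=-C\|P_B\mathbf 1_B\chi_\Gamma f\|^2 .
$$
Now sum over $\Gamma$ using (13). ∎

### 4.3. Absence of binding for five or more particles

Suppose that $N\ge5$ particles bind. Let $\Psi\ge0$ be their normalised internal ground state, multiplied by a normalised Gaussian in the centre of mass. Below, $o(1)$ refers to the limit in which the width of this Gaussian diverges, with everything else fixed. In particular, $\|(H_N-E_N)\Psi\|=o(1)$.

Let $d_B=\min_{j\notin B}|x_j-z_B|$. For $z\in\mathbb R^3$, let $t_k=t_k(z)$ be the distance from $z$ to its $k$-th nearest particle. This is a $1$-Lipschitz function of the configuration. With a constant $L\ge1$ to be fixed in Step 2, define
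$$
g_{k,z}=(L+t_k(z))^{-13},\qquad Z=\sum_{k=5}^Nk^5\int_{\mathbb R^3}\|g_{k,z}\Psi\|^2\,dz,\qquad A=\sum_{|B|=4}\|(1+d_B)^{-2}P_B\Psi\|^2 .
$$
Thus $Z$ measures how often five particles are close to each other, and $A$ how often a four-body molecule has a neighbour. Neither depends on the Gaussian. Since $\int g_{k,z}^2\,dz\le CN$ pointwise, we have $0<Z<\infty$.

We shall prove
$$
A\le C\tau^2Z\qquad\text{and}\qquad Z\le CA .\tag{15}
$$
By Lemma 7(a), these bounds are incompatible once $M$ exceeds a constant independent of $N$ and $\lambda$. Both are obtained by testing the ground state equation and comparing with a smaller system, as in Lieb's bound on ionisation [12].

**Step 1: Molecules repel their neighbours.** Let $I_B$ be the interaction between $B$ and the other particles, and put
$$
V_B=\sum_{j\notin B}\mathbf 1(|x_j-z_B|\le1),\qquad R_B=2+D(X_B),\qquad n_B=\sum_{j\notin B}\mathbf 1(|x_j-z_B|\le R_B).
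$$
Suppose that $X_B\in\Omega_4$. Consider another particle that is bonded to a particle of $B$, or lies within distance $1$ of $z_B$. It is within distance $5$ of all four particles of $B$, and it cannot be bonded to all of them. Its interaction with $B$ is therefore at least $M-6h^{-2}\ge1$. Any other particle has nonnegative interaction with $B$. Consequently, for all configurations,
$$
I_B\ge V_B-C\,\mathbf 1(X_B\notin\Omega_4)\,n_B .\tag{16}
$$

Test the equation for $\Psi$ against $P_B\Psi$. Since $H_{N-4}\ge E_{N-4}\ge E_N-E_4$,
$$
o(1)\ge\tfrac14\|\nabla_{z_B}P_B\Psi\|^2+\langle P_B\Psi,I_B\Psi\rangle .
$$
Both $\Psi$ and $P_B\Psi$ are nonnegative, so we may insert the pointwise bound (16). The potential $V_B$ commutes with $P_B$, and $1+d_B\le2R_B$ wherever $n_B\neq0$. By (5) and the Cauchy–Schwarz inequality,
$$
\begin{aligned}
\|(1+d_B)^{-2}P_B\Psi\|^2&\le C\langle P_B\Psi,\mathbf 1(X_B\notin\Omega_4)\,n_B\Psi\rangle+o(1)\\
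&\le C\tau\,\|(1+d_B)^{-2}P_B\Psi\|\,\|R_B^{-13}n_B\Psi\|+o(1).
\end{aligned}
$$
Hence $A\le C\tau^2\langle\Psi,\sum_BR_B^{-26}n_B^2\,\Psi\rangle$.

The square $n_B^2$ counts ordered pairs $(j,j')$. Each pair gives a set $S=B\cup\{j,j'\}$ of five or six particles within distance $R_B$ of $z_B$, and
$$
R_B^{-26}\le C\int_{\mathbb R^3}\big(L+\max_{i\in S}|x_i-z|\big)^{-26}\,dz .
$$
Each $S$ arises at most $30$ times. For given $z$, at most $k^5$ such sets have the $k$-th nearest particle as their farthest member, and none does if $k<5$. This proves the first bound in (15).

**Step 2: Removing the particles in a ball.** Fix $k\ge5$ and $z$, and put $f=g_{k,z}\Psi$. Since $|\nabla g_{k,z}|\le13g_{k,z}/L$,
$$
\langle f,(H_N-E_N)f\rangle\le(13/L)^2\|f\|^2+\mathcal R_{k,z},\qquad \mathcal R_{k,z}=|\langle g_{k,z}^2\Psi,(H_N-E_N)\Psi\rangle| .\tag{17}
$$
The errors satisfy $\sum_kk^4\int\mathcal R_{k,z}\,dz=o(1)$.

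For $r>0$, set $\varrho=t_k+r$. Use the partition (6) with $\sigma_i=|x_i-z|-\varrho$, for which $|\nabla\sigma_i|\le2$. Its members $\chi_T$ are indexed by subsets $T\subset\{1,\dots,N\}$. Where $\chi_T\neq0$, the set $T$ contains every particle in the closed ball of radius $\varrho$ around $z$, and lies within distance $\varrho+1$ of $z$. In particular, $|T|\ge k\geq5$. By subadditivity and (12), the Hamiltonian of the remaining particles satisfies
$$
H_{T^c}-E_N\ge-E_{|T|}\ge\beta|T| .
$$

Let $F(\varrho)$ be the number of particles plus the number of bonds in that closed ball. The IMS error and the attraction between $T$ and $T^c$ are both at most $C(F(\varrho+3)-F(\varrho))$. If $\mathcal W_T$ counts the collisions within $T$, then (3) gives
$$
(\beta-\alpha)|T|+\mathcal W_T\ge cF(\varrho).
$$
Applying (14) to the particles of $T$, we obtain
$$
\langle f,(H_N-E_N)f\rangle\ge\big\langle f,\big[cF(\varrho)-C(F(\varrho+3)-F(\varrho))\big]f\big\rangle-C\sum_T\sum_{B\subset T}\|P_B\mathbf 1_{B,T}\chi_Tf\|^2 .
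$$
Here $\mathbf 1_{B,T}$ indicates that $B$ is an isolated tetrahedron among the particles of $T$.

Average over $r>0$ with $d\nu=L^{-1}e^{-r/L}dr$. We have $\int F(\varrho+3)\,d\nu\le e^{3/L}\int F(\varrho)\,d\nu$ and $F(\varrho)\ge k$. Fix $L$ so that $C(e^{3/L}-1)\le c/2$ and $(13/L)^2\le c/4$. Then (17) gives
$$
k\|f\|^2\le C\int\sum_T\sum_{B\subset T}\|P_B\mathbf 1_{B,T}\chi_Tf\|^2\,d\nu+C\mathcal R_{k,z}.\tag{18}
$$

**Step 3: Balls with many particles.** Let $\mathcal D=\{k\le\Lambda(L+t_k)^3\}$, and split $f=\mathbf 1_{\mathcal D}f+\mathbf 1_{\mathcal D^c}f$ on the right of (18). Distinct isolated tetrahedra are disjoint and more than $2$ apart. Hence $\sum_B\mathbf 1_{B,T}\le(\varrho+2)^3$ wherever $\chi_T\ne0$.

The $\nu$-average of this bound is at most $C(L+t_k)^3$, which is at most $Ck/\Lambda$ on $\mathcal D^c$. Since $P_B\le1$, the contribution of $\mathbf 1_{\mathcal D^c}f$ is at most $Ck\|f\|^2/\Lambda$. We fix $\Lambda$ large enough to absorb it into the left-hand side. Thus (18) holds with $\mathbf 1_{\mathcal D}f$ in place of $f$ on the right.

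**Step 4: Balls with few particles.** Multiply this inequality by $k^4$, sum over $k$ and integrate over $z$. If $B\subset T$ and $\chi_T\ne0$, then $|z-z_B|\le t_k+r+1$. By (13),
$$
Z\le C\sum_B\|P_B(q_B\Psi)\|^2+o(1),\qquad q_B^2=\sum_{k=5}^Nk^4\int\mathbf 1_{\mathcal D}\,g_{k,z}^2\;\nu\{r:|z-z_B|\le t_k+r+1\}\,dz .
$$
On $\mathcal D$, we have $k^4\le Ck^{-2}(L+t_k)^{18}$. By Markov's inequality, the $\nu$-measure above is at most $C(L+t_k)^8(L+t_k+|z-z_B|)^{-8}$.

Finally, $d_B\le t_k+|z-z_B|$, because one of the $k\ge5$ particles nearest to $z$ lies outside $B$. It follows that
$$
q_B^2\le C\sum_{k=5}^Nk^{-2}\int(L+t_k+|z-z_B|)^{-8}\,dz\le C(1+d_B)^{-4}.
$$
Since $P_B$ preserves positivity and commutes with $d_B$, we get $Z\le CA$. This proves (15). Hence no $N\ge5$ binds when $M$ is large.

### 4.4. Conclusion of the proof of Theorem 2

Fix such an $M$. By Lemmas 4 and 6, $E_2=0$ at $\lambda=1.41$ and $E_2<0$ at $\lambda=1.42$. The first statement persists for slightly larger $\lambda$, since $\omega_2-1.41-0.004>0$. Thus the largest $\lambda$ with $E_2=0$ is a number $\lambda_*\in(1.41,1.42)$.

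Let $u_\lambda$ solve $-2u''+vu=0$ with $u(0)=0$ and $u'(0)=1$. By Sturm's theorem, $E_2=0$ if and only if $u_\lambda>0$ on $(0,\infty)$. Since $u_\lambda$ is affine beyond $5$, we have $u_{\lambda_*}(5)>0$ and $u_{\lambda_*}'(5)\ge0$. The derivative must vanish, since otherwise positivity would persist beyond $\lambda_*$.

For $\lambda<\lambda_*$, Sturm comparison gives $u_\lambda'(5)>0$. The scattering length is then [13, Appendix C]
$$
a=5-u_\lambda(5)/u_\lambda'(5).
$$
It is finite and tends to $-\infty$ as $\lambda\uparrow\lambda_*$. Choose $\lambda<\lambda_*$ with $a<0$. Then $E_2=0>E_3$, so exactly three and four particles bind. The rescaling $v\mapsto\ell^{-2}v(\cdot/\ell)$ produces every negative value of $a$.

By induction, $E_N$ is the least energy of a partition into groups of one, three and four particles. We have $2E_3\ge-6\alpha>E_4$, as well as $E_3+E_1>E_4$ and $3E_1>E_3$. Apart from groups of four, an optimal partition therefore consists of either one group of three or at most two single particles. This is (2). ∎

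## 5. Local exclusion principle: proof of Proposition 3

*Proof of (3).* Tile space by cubes of side $1/4$, with occupation numbers $n_Q$. Each cube is within distance $2$ of a bounded number of cubes, so
$$
\mathcal N([0,2])\le C\sum_Qn_Q^2=CN+C\sum_Qn_Q(n_Q-1).
$$
Two points in the same cube are less than $1/2$ apart, and (3) follows. ∎

*Proof of (4).* We combine the classical bound for positive definite potentials [7] with a greedy grouping of boxes, similar to the pivot method of [1].

**Step 1: Localisation into boxes.** Let $n_r$ be the number of particles in $Q_r=r+[0,1)^3$, for $r\in\mathbb Z^3$. Among the occupied boxes not yet assigned to a group, choose one, $Q_r$, with the most particles. Its group consists of all unassigned occupied boxes $Q_{r'}$ with $|r'-r|_\infty\le2$. Repeat until no occupied box is left.

**Step 2: Pairs within a group.** A group has diameter at most $5\sqrt3<9$, so $\varphi=1$ for all its pairs. If it contains $m$ particles, positive definiteness bounds their interaction from below by $-mw(0)/2$. These terms add up to $-Nw(0)/2$.

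**Step 3: Pairs in different groups.** Consider two particles at distance at most $10$. Suppose that one lies in a box $Q_{r'}$ of the group of $Q_r$, and the other in a box $Q_{r''}$ of a later group. Then $n_{r'}\le n_r$ and $|r''-r|_\infty\ge3$. Every point of $Q_r$ is therefore at a distance between $2$ and $10+4\sqrt3<17$ from every point of $Q_{r''}$.

Given $r$ and $r''$, there are at most $125$ choices of $r'$, and thus at most $125\,n_rn_{r''}$ such pairs. Their total number is at most $125\,\mathcal N([2,17])$. Since $|\varphi w|\le w(0)$, this proves (4). ∎

*Proof of (5).* We follow the treatment of boxes with few particles in [17, Section 5]. Let $d=\operatorname{dist}(\cdot,Y)$, and tile space by cubes of side $r\ge1$. If a cube $Q$ meets $\{d\le r\}$, then the concentric cube $5Q$ contains $B(y,1)$ for some $y\in Y$.

Let $m$ be the mean of $f$ over $5Q$. The Poincaré–Sobolev inequality gives $\|f-m\|_{L^6(5Q)}\le C\|\nabla f\|_{L^2(5Q)}$. By Hölder's inequality,
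$$
|m|^2\le C\int_{B(y,1)}|f|^2+C\int_{5Q}|\nabla f|^2,\qquad\int_Q|f|^2\le2r^3|m|^2+Cr^2\int_{5Q}|\nabla f|^2 .
$$
The cubes $5Q$ have bounded overlap, so
$$
\mathbf 1(d\le r)\le Cr^3\Big(-\Delta+\sum_{y\in Y}\mathbf 1(|\cdot-y|\le1)\Big).
$$
Multiplying by $r^{-4}$ and summing over $r=1,2,4,\dots$ gives (5). ∎

## Appendix A. Confinement energy: proof of Lemma 5

For $n\ge2$, $\mu_n$ is at least the bottom of the spectrum of $-2\Delta+\kappa\mathbf 1(|x|>4)$ on $L^2(\mathbb R^3)$. This nonnegative operator has essential spectrum $[\kappa,\infty)$ and trivial kernel. Hence $\mu_n>0$.

For the limit, we use the validity of Hartree theory for confined bosons [11, Section 3], in the following form. For $T>0$ and bounded even $b$, consider
$$
\sum_{i=1}^m-\Delta_i+\frac T{m-1}\sum_{i<j}b(x_i-x_j)
$$
with Dirichlet conditions in $B(0,5)$. As $m\to\infty$, its ground state energy per particle converges to
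$$
e_{\mathrm H}(T)=\min\Big\{\int|\nabla u|^2+\frac T2\iint b(x-y)|u(x)|^2|u(y)|^2:\ u\in H_0^1(B(0,5)),\ \|u\|_2=1\Big\}.
$$

Apply (6) to the single function $\sigma=D-4$. The IMS error is at most $5$. On the piece where $D>4$, we have $\mathcal A_n\ge\kappa n$. On the piece where $D<5$, fix $x_n$ and drop its kinetic energy and its interactions. The other particles are then confined to $B(x_n,5)$. Since $b\ge0$, we may lower the coupling to $T/(n-2)$ for large $n$. Therefore
$$
\liminf_{n\to\infty}\mu_n/n\ge\min\{\kappa,e_{\mathrm H}(T)\}\qquad\text{for every }T>0 .
$$

The trial function $u_0$ shows that $e_{\mathrm H}(T)\le\kappa$. As $T\to\infty$, a subsequence of minimisers thus converges, weakly in $H^1_0$ and strongly in $L^2$, to a normalised $u$ with $\iint b(x-y)|u(x)|^2|u(y)|^2=0$.

Since $b$ is continuous and positive for $1<|x|\le10$, the support of $u$ has diameter at most $1$. By the isodiametric inequality, its volume is at most that of $B(0,1/2)$. The Faber–Krahn inequality then gives $\int|\nabla u|^2\ge\kappa$. By weak lower semicontinuity, $e_{\mathrm H}(T)\to\kappa$, which proves the lemma. ∎
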